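\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{restated}{Theorem}
\theoremstyle{definition}
\newtheorem{algorithm}{Algorithm}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\wt}{wt}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\DistNP}{\mathsf{DistNP}}
\newcommand{\HeurBPP}{\mathsf{HeurBPP}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cell}{\mathcal{C}}
\newcommand{\Bad}{\mathcal{B}}
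\newcommand{\Find}{\mathsf{Find}}
\newcommand{\Solve}{\mathsf{Solve}}

\begin{document}

\title{Hardness Amplification in NP without Balance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We amplify average-case hardness within $\NP$ to \emph{every} inverse polynomial advantage. Fix any constant $c$. Suppose that every $\NP$ language can be predicted in probabilistic polynomial time with probability $\frac12+N^{-c}$ on inputs of length $N$, under every samplable distribution. We show that then $\DistNP\subseteq\HeurBPP$. The same conclusion follows from predictors for the uniform distribution alone, provided that they toss at most $N$ coins.

Against uniform algorithms, Trevisan [\emph{STOC}, 2005] reached advantage $(\log N)^{-\alpha}$ for a constant $\alpha>0$. Against circuits, Healy, Vadhan and Viola [\emph{SIAM J. Comput.}, 2006] went below $1/N$ when the initial hard function is balanced, and showed that black-box amplification needs this assumption. We assume nothing about balance.

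Our amplified problem asks whether a random hash function takes a small value somewhere on a fixed $\NP$ set. A predictor for this problem either reveals elements of the set, from which we extract witnesses, or reveals the direction in which the problem is biased. In the second case we build the predictor into a new problem with smaller bias. After a constant number of rounds only the first case is left.
\end{abstract}

\section{Introduction}

We study how well languages in $\NP$ can be \emph{predicted}. A predictor for a language $L$ is a probabilistic polynomial time algorithm $A$ that outputs a guess for $L(\xi)$. Its \emph{advantage} under a distribution $\D_N$ on $\bits^N$ is $\Pr_{\xi\sim\D_N}[A(\xi)=L(\xi)]-\frac12$. Let $\DistNP$ be the class of pairs $(L,\D)$ in which $L\in\NP$ and $\D$ is a polynomial time samplable ensemble. There are two very different senses in which this class could be easy.
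\begin{itemize}
\item Every problem in it has a predictor with a tiny advantage, say $N^{-100}$.
\item Every problem in it can be solved on all but a $\delta$ fraction of the inputs in time $\poly(N/\delta)$, for every $\delta$. This is the statement $\DistNP\subseteq\HeurBPP$.
\end{itemize}
Hardness amplification within $\NP$ asks whether the first statement implies the second.

\paragraph{The role of balance.}
A language that cannot be predicted with advantage $\eps$ must contain about a $\frac12\pm\eps$ fraction of the inputs, since otherwise a constant guess predicts it. In a class closed under complement one arranges this by taking the XOR of many copies of a mildly hard function $f$. Inside $\NP$ one combines the copies by a monotone function instead, and that function has to be tuned to the density of $f^{-1}(1)$, to about $\log(1/\eps)$ bits of precision.

The density is unknown. The usual remedy is to try different guesses at different input lengths. But the length $N$ carries only $\log N$ bits, so this remedy is exhausted at $\eps\approx1/N$. Healy, Vadhan and Viola~\cite{HVV06} went past this point, against circuits, by assuming that $f$ is balanced. They also proved that this assumption is necessary for black-box amplification procedures such as theirs.

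\paragraph{Amplification below $1/N$.}
Our main result reaches every inverse polynomial, against uniform algorithms and with no balance assumption.

\begin{theorem}[Main, informal; see Theorem~\ref{thm:main}]\label{thm:informal}
Let $c$ be any constant, and suppose that $\DistNP\not\subseteq\HeurBPP$. Then both of the following hold.
\begin{enumerate}
\item Some problem in $\DistNP$ has no predictor with advantage $N^{-c}$.
\item Some language in $\NP$ has no predictor that tosses at most $N$ coins and has advantage $N^{-c}$ under the uniform distribution.
\end{enumerate}
\end{theorem}

Here $N$ is the actual bit length of the instance, so the exponent $c$ cannot be gained by padding. Also, ``no predictor'' means that every predictor falls short for infinitely many $N$. The bound on the coins in the second item can be traded for the standard derandomization hypothesis.

\begin{corollary}[Informal; see Corollary~\ref{cor:derand}]
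If $\mathsf{prP}=\mathsf{prBPP}$ and $\DistNP\not\subseteq\HeurBPP$, then for every $c$ some language in $\NP$ has no predictor with advantage $N^{-c}$ under the uniform distribution.
\end{corollary}

The negative result of~\cite{HVV06} does not apply because our construction is not black-box. It defines a sequence of problems, and each of them contains the code of the predictors for the earlier ones.

\subsection{Related work}

Hardness amplification within $\NP$ was initiated by O'Donnell~\cite{OD04}. Against polynomial size circuits he reached advantage $N^{-1/2+\gamma}$ starting from a balanced function, and $N^{-1/3+\gamma}$ in general, for every $\gamma>0$. Healy, Vadhan and Viola~\cite{HVV06} reached $N^{-\omega(1)}$ starting from a balanced function. They use nondeterminism to evaluate a disjunction over superpolynomially many pseudorandom inputs, and so do we.

The reductions in these works are non-uniform. The uniform problem was studied by Trevisan~\cite{Tre03,Tre05}, who showed that advantage $(\log N)^{-\alpha}$ on uniform inputs, for a suitable constant $\alpha>0$, implies that $\NP$ is easy on average. This is the closest earlier result, and the best published one that we know for uniform algorithms. It implies both items of Theorem~\ref{thm:informal} with $(\log N)^{-\alpha}$ in place of $N^{-c}$, and it needs no bound on the coins. We take two devices from this line of work: placing a guess in the input length, and checking candidate solutions by means of witnesses.

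Buresh-Oppenheim, Kabanets and Santhanam~\cite{BKS06} recast the uniform problem as list-decoding of monotone codes, and gave another proof of Trevisan's bound. Impagliazzo, Jaiswal, Kabanets and Wigderson~\cite{IJKW10} obtained inverse polynomial advantage for the larger class $\mathsf{P}^{\NP}_{\parallel}$, where XOR is available. Gopalan and Guruswami~\cite{GG11} treat the case in which both the hypothesis and the conclusion concern deterministic algorithms, and reach agreement close to $3/4$. Our conclusion is always a randomized algorithm, so their result and ours are incomparable.

Several other ideas that we use are known. Isolating a witness by hashing is due to Valiant and Vazirani~\cite{VV86}, and it was applied to average-case search problems by Ben-David, Chor, Goldreich and Luby~\cite{BCGL92}. Perturbing a low degree polynomial by a product of polynomials, as a substitute for independent noise, is the idea of the short code~\cite{BGHMRS15}. A sampler that runs the algorithm it is meant to defeat appears in the work of Gutfreund, Shaltiel and Ta-Shma~\cite{GST07}.

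\subsection{The search algorithm}

Fix an $\NP$ search problem. We encode it as an $\NP$ set $Y\subseteq\F_2^d$. Roughly, an element of $Y$ is a long tuple of true statements about parities of witnesses. An instance of the amplified problem is a hash function, and the question is whether some $y\in Y$ has a hash value below a given threshold. We call this a \emph{hashing test}. If the expected number of such $y$ is $\mu$, then the answer is ``no'' with probability about $e^{-\mu}$. So the test is balanced when $\mu=\ln2$, but we cannot choose the threshold accordingly because we do not know $|Y|$.

Write the predictor $A$ and the answer $F$ as $\pm1$ random variables. The proof is organized around the identity
\[
\E[AF]=\Cov(A,F)+\E[A]\cdot\E[F].
\]
The left hand side is at least an inverse polynomial, so one of the terms on the right is as well.

Suppose first that the covariance is noticeable. Then $A$ must be sensitive to the hash values of points of $Y$. We choose a hash family in which the values on any affine hyperplane can be resampled while all other values stay fixed. The stability of $A$ under this operation is a function of the hyperplane, and the points to which $A$ is sensitive are heavy Fourier coefficients of that function. The Goldreich--Levin algorithm therefore finds elements of $Y$. A hybrid argument, together with a second use of Goldreich--Levin, turns this ability into witnesses for almost all inputs.

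Suppose now that the second term is noticeable. Then $\E[A]$, which we can estimate by sampling, has the same sign as $\E[F]$. In other words, the predictor tells us whether the threshold is too high or too low. Polynomially many input lengths let us ask this about polynomially many thresholds, and so we learn $\log n$ bits of the right threshold, where $n$ is the input length of the search problem.

The next problem computes these bits by itself, and spends its own input length on the next $\log n$ bits. This makes its sampler or verifier slower, but its instances become longer only by a constant factor. The required precision therefore stays fixed while the achieved precision improves. After a constant number of rounds $\E[F]$ is too small for the second term to be noticeable.

\subsection{Future directions}

Our method leaves three cases open. First, for the uniform distribution and predictors with arbitrarily many coins, we get below $1/N$ only under the hypothesis $\mathsf{prP}=\mathsf{prBPP}$. The difficulty is that a verifier has no randomness other than its input. Second, our hard problem depends on $c$, and we do not obtain a single problem on which every predictor has negligible advantage. Third, the argument does not remove the balance assumption against circuits, since a non-uniform predictor cannot be built into an $\NP$ verifier.

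\section{Preliminaries and Notation}

We identify $\bits$ with $\F_2$, and treat languages and predictors as taking values in $\{\pm1\}$, with $+1$ for ``yes''. Thus advantage $\gamma$ means $\E[A\cdot L]=2\gamma$. Expectations and covariances that involve an algorithm include its coins. As usual, we let algorithms sample uniformly from sets whose size is not a power of two. Arithmetic in $\F_{2^t}$ can be set up deterministically in time $\poly(t)$~\cite{Sho90}.

\subsection{Distributional problems}

An ensemble $\D=(\D_N)$ is \emph{samplable} if a probabilistic polynomial time algorithm outputs a sample of $\D_N$ on input $1^N$. All ensembles that we construct have $\D_N$ supported on $\bits^N$.

A pair $(L,\D)$ is in $\HeurBPP$ if some randomized algorithm, on input $(x,1^n,\delta)$, runs in time $\poly(n/\delta)$ and has error probability less than $1/4$ on all but a $\delta$ fraction of $x\sim\D_n$.

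\begin{theorem}[Impagliazzo and Levin~\cite{IL90}; see {\cite[Chapter 5]{BT06}}]\label{thm:IL}
If every language in $\NP$ is in $\HeurBPP$ under the uniform distribution, then $\DistNP\subseteq\HeurBPP$.
\end{theorem}

\subsection{The Goldreich--Levin algorithm}

For $\varphi:\F_2^t\to\mathbb{R}$ let $\widehat\varphi(\zeta)=\E_\lambda[\varphi(\lambda)(-1)^{\ip{\lambda}{\zeta}}]$. A \emph{sampling oracle} for $\varphi$ answers a query $\lambda$ with a random number in $[-1,1]$ whose mean is $\varphi(\lambda)$, independently in different calls.

\begin{theorem}[\cite{GL89,KM93}]\label{thm:GL}
Given a threshold $\gamma>0$ and a sampling oracle for $\varphi:\F_2^t\to[-1,1]$, one can output in time $\poly(t/\gamma)$ a list of at most $4/\gamma^2$ vectors which, with probability at least $1/2$, contains every $\zeta$ with $|\widehat\varphi(\zeta)|\ge\gamma$.
\end{theorem}

The algorithm of~\cite{KM93} accesses $\varphi$ only to estimate signed averages of products of two values of $\varphi$. For this purpose a sampling oracle is as good as an exact one.

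\section{Hashing Tests}\label{sec:tests}

In this section we define the tests and state the two decoding theorems that we need. Fix a polynomial time relation $R(x,w)$. By padding, we assume that the witnesses for $x\in\bits^n$ have length $m=m(n)\ge n$, and that $m+1$ is a power of two. The statements below are for all sufficiently large $n$.

\subsection{Puzzles and queries}

A \emph{puzzle} is a tuple $p=(x,l,H,t)$ with
\[
x\in\bits^n,\qquad l\in\{1,\dots,m+1\},\qquad H\in\F_2^{(m+1)\times m},\qquad t\in\F_2^{m+1}.
\]
A \emph{solution} of $p$ is a string $w$ such that $R(x,w)$ holds and $Hw$ agrees with $t$ in the first $l$ coordinates. The puzzle is \emph{isolating} if it has exactly one solution, which we then denote by $w_p$.

\begin{claim}[\cite{VV86}]\label{claim:VV}
If $x$ has a witness, then at least a $\frac1{8(m+1)}$ fraction of the puzzles with first component $x$ are isolating.
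\end{claim}
\begin{proof}
Let $x$ have $K\ge1$ witnesses. There is $l\in\{1,\dots,m+1\}$ with $\theta:=K2^{-l}\in(\frac14,\frac12]$. For this $l$ and random $(H,t)$, the witnesses are solutions pairwise independently, each with probability $2^{-l}$. So there is exactly one solution with probability at least $\theta-\theta^2\ge\frac18$.
\end{proof}

A \emph{query} is a triple $z=(p,r,\sigma)$, where $p$ is a puzzle, $r\in\F_2^m$ and $\sigma\in\F_2$. It is \emph{positive} if $p$ has a solution $w$ with $\ip rw=\sigma$. Let $Z$ be the set of positive queries, and put
\[
\delta=\frac1{32n(m+1)},\qquad k=\frac n\delta,\qquad Y=Z^k .
\]
The $k$-tuples of queries are in natural bijection with $\F_2^d$ for some $d=\poly(n)$, and we view $Y$ as a subset of $\F_2^d$. Membership in $Y$ is an $\NP$ statement. If some $x\in\bits^n$ has a witness, then $|Z|\ge2^m$, and in particular $|Y|\ge2^k$.

\subsection{The tests and their bias}

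The tests depend on two efficiently computable parameters, to be chosen in Section~\ref{sec:construction}. They are an inverse polynomial $\eps=\eps(n)\le1/n$ and an integer $s=s(n)$ such that
\begin{equation}\label{eq:params}
\eps^{-3}\le2^s\le\poly(n).
\end{equation}
Set $b=2s+1$ and $\eta=2^{-s/2}$. Then $b\le d$, $\eta=o(\eps)$ and $2^{-n}=o(\eta^2)$.

We hash in two stages. For $a\in\{0,\dots,d\}$, $M\in\F_2^{d\times d}$ and $v\in\F_2^d$, define the \emph{cell}
\[
\cell_a(M,v)=\{y\in\F_2^d:\ My\text{ agrees with }v\text{ in the first }a\text{ coordinates}\}.
\]
For random $(M,v)$, the events $y\in\cell_a(M,v)$ are pairwise independent and have probability $2^{-a}$.

For the second stage let $\mathcal G$ be the space of polynomials of degree less than $2n$ over $\F_{2^d}$. We identify $\F_{2^d}$ with $\F_2^d$, and write $g(y)\in\F_2^b$ for the first $b$ bits of the value of $g\in\mathcal G$ at $y$. Let $\mathcal H=\mathcal G^{d+1}$. For $h=(g_0,\dots,g_d)\in\mathcal H$ define
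\[
h(y)=g_0(y)+\sum_{i=1}^d y_i\,g_i(y)\in\F_2^b .
\]
The values of a random $g\in\mathcal G$ are uniform and $2n$-wise independent. Hence the same holds for a random $h\in\mathcal H$. For each $y$ the map $h\mapsto h(y)$ is $\F_2$-linear.

A \emph{seed} is a triple $\omega=(M,v,h)$. It is a string of $W=(2n+1)d(d+1)$ bits, and a random seed is always uniformly distributed.

\begin{definition}[Hashing test]
A \emph{test} is a pair of integers $\tau=(a,u)$ with $0\le a\le d$ and $2^s\le u<2^{s+1}$. Reading $h(y)$ as an integer in $[0,2^b)$, define
\[
F_\tau(M,v,h)=\begin{cases}+1&\text{if }h(y)<u\text{ for some }y\in Y\cap\cell_a(M,v),\\-1&\text{otherwise.}\end{cases}
\]
The \emph{load} of $\tau$ is $\mu(\tau)=|Y|\,2^{-a}\,u\,2^{-b}$.
\end{definition}

Given $(1^n,\tau,\omega)$, the statement $F_\tau(\omega)=+1$ is in $\NP$.

When a test is fixed we use the following notation. Let $\pi=u2^{-b}$, so that $2^{-s-1}\le\pi\le\eta^2$, and let $P=Y\cap\cell_a(M,v)$. Let $I_y(h)$ be the indicator of the event $h(y)<u$, and put
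\[
G=\prod_{y\in P}(1-I_y),\qquad
G'=\sum_{S\subseteq P,\ |S|<n}(-1)^{|S|}\prod_{y\in S}I_y .
\]
Thus $F_\tau=1-2G$, and $G'$ is a truncated inclusion--exclusion formula for $G$.

\begin{lemma}\label{lem:bias}
Let $\tau$ be a test with load $\mu\le2$, and let $\psi(\mu)=1-2e^{-\mu}$. Then:
\begin{enumerate}
\item $\Pr_{M,v}[\pi|P|>3]\le2\eta^2$.
\item If $\pi|P|\le3$, then $\E_h|G-G'|\le2^{-n}$.
\item $\E_{M,v}\big|\E_h[F_\tau]-\psi(\mu)\big|\le3\eta$. In particular, $|\E[F_\tau]-\psi(\mu)|\le3\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By pairwise independence, $\pi|P|$ has mean $\mu$ and variance at most $\pi\mu\le2\eta^2$. Chebyshev's inequality gives the first item. We also get $\E\big|\pi|P|-\mu\big|\le\sqrt2\,\eta$.

The Bonferroni inequalities give $|G-G'|\le\sum_{S\subseteq P,|S|=n}\prod_{y\in S}I_y$ pointwise. The expectation of the right hand side is $\binom{|P|}n\pi^n\le3^n/n!\le2^{-n}$. This is the second item.

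For the third item, suppose that $\pi|P|\le3$. The last calculation also applies to fully independent indicators of mean $\pi$, and these give the same value of $\E[G']$. Hence
\[
\big|\E_h[G]-(1-\pi)^{|P|}\big|\le2^{1-n}.
\]
Since $e^{-\pi}(1-\pi^2)\le1-\pi\le e^{-\pi}$, we have
\[
0\le e^{-\pi|P|}-(1-\pi)^{|P|}\le\pi^2|P|e^{-\pi|P|}\le\eta^2 .
\]
We now use that $e^{-x}$ is $1$-Lipschitz on $[0,\infty)$, and bound the contribution of the event $\pi|P|>3$ by its probability. This gives
\[
\E_{M,v}\big|\E_h[G]-e^{-\mu}\big|\le\sqrt2\,\eta+3\eta^2+2^{1-n}\le\tfrac32\eta.\qedhere
\]
\end{proof}

\subsection{Decoding a test}

Decoding passes through the following object.

\begin{definition}[Finder]
Let $\Phi$ be a randomized procedure that, given $(M,v)$, outputs either an element of $\cell_a(M,v)$ or $\bot$. We call $\Phi$ an \emph{$(a,\Lambda)$-finder} if
\[
\Pr_{M,v,\Phi}[\Phi(M,v)\in Y]\ge\frac1\Lambda\qquad\text{and}\qquad|Y|\,2^{-a}\le\Lambda .
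\]
\end{definition}

A finder need not know when it has succeeded, and it supplies no proof of membership in $Y$. We prove the next two theorems in Sections~\ref{sec:find} and~\ref{sec:solve}.

\begin{theorem}[Predictors yield finders]\label{thm:find}
There are a polynomial time oracle algorithm $\Find$ and an efficiently computable $\Lambda=\Lambda(n)\le\poly(n)$ with the following property. Let $\tau=(a,u)$ be a test with $\mu(\tau)\le2$. Let $A$ be a randomized procedure from seeds to $\{\pm1\}$ such that $\Cov(A,F_\tau)\ge\eps$. Then $\Find^A_a$ is an $(a,\Lambda)$-finder.
\end{theorem}

\begin{theorem}[Finders yield witnesses]\label{thm:solve}
For every efficiently computable $\Lambda\le\poly(n)$ there is a polynomial time oracle algorithm $\Solve$ that outputs only valid witnesses and has the following property. If $\Phi$ is an $(a,\Lambda)$-finder, then
\[
\Pr_{x\in\bits^n,\ \mathrm{coins}}\big[x\text{ has a witness and }\Solve^\Phi_a(x)\text{ finds none}\big]\le\frac1n .
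\]
\end{theorem}

\section{The Amplified Problems and the Search Algorithm}\label{sec:construction}

\begin{theorem}[Main Theorem]\label{thm:main}
Let $c$ be a positive integer, and assume one of the following.
\begin{enumerate}
\item[\textup{(S)}] For every $L\in\NP$ and every samplable ensemble $\D$ with $\D_N$ supported on $\bits^N$, some predictor has advantage at least $N^{-c}$ under $\D_N$ for all sufficiently large $N$.
\item[\textup{(U)}] For every $L\in\NP$, some predictor tosses at most $N$ coins on inputs of length $N$, and has advantage at least $N^{-c}$ under the uniform distribution on $\bits^N$ for all sufficiently large $N$.
\end{enumerate}
Then $\DistNP\subseteq\HeurBPP$.
\end{theorem}

\begin{corollary}\label{cor:derand}
If $\mathsf{prP}=\mathsf{prBPP}$, then Theorem~\ref{thm:main} holds with the bound on the coins removed from \textup{(U)}.
\end{corollary}
\begin{proof}
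Let $A$ have advantage $N^{-c}$. By the hypothesis, for every input we can approximate the mean output of $A$ to within $N^{-c}$ in deterministic polynomial time. We may take the approximation to be a dyadic rational in $[-1,1]$ with $O(\log N)$ bits. Output a random sign with this mean. The new predictor tosses $O(\log N)$ coins and has advantage at least $N^{-c}/2\ge N^{-c-1}$. So (U) holds with $c+1$ in place of $c$.
\end{proof}

The rest of this section describes an algorithm that finds witnesses for the relation $R$ of Section~\ref{sec:tests}. We treat (S) and (U) together, since they differ in only one step.

\subsection{Parameters}

Let $q=q(n)$ be the least power of two that is larger than $d$. Fix an integer constant $C$ such that $W+q\le n^{C-1}$ for all large $n$. Note that $W$ and $q$ do not depend on $\eps$ or $s$. Define
\[
\eps=n^{-c(C+1)},\qquad J=3c(C+1)+1,\qquad s=(J-1)\log_2q .
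\]
Then $J$ is a constant and $2^s=q^{J-1}$, so \eqref{eq:params} holds.

There are $J$ rounds, and each round determines one \emph{digit} in $\{0,\dots,q-1\}$. A sequence of $j\ge1$ digits specifies the test
\[
\tau(i_1,\dots,i_j)=\Big(d-\min\{i_1,d\},\ \ 2^s+\sum_{j'=2}^{j}i_{j'}\,q^{J-j'}\Big).
\]
The first digit sets the order of magnitude of the load, and the others refine it.

Round $j$ uses the input lengths
\[
N_j(n,i)=10^jn^C+i,\qquad0\le i<q .
\]
As $(n+1)^C-n^C\ge q$, such a length determines $n$ and $i$ once $j$ is fixed. For large $n$ all of these lengths are at most $n^{C+1}/2$. Therefore advantage $N^{-c}$ at any of them implies
\begin{equation}\label{eq:adv}
\E[A\cdot L]\ge4\eps .
\end{equation}

\subsection{The amplified problems}

For $j=1,\dots,J$ we define a problem $(L_j,\D^j)$, and we let $A_j$ be a predictor for it given by the hypothesis. Under (U) the ensemble $\D^j$ is uniform. At lengths that are not of the form $N_j(n,i)$ with $n$ large, the language $L_j$ is empty and $\D^j$ is uniform. Let
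\[
\alpha_{j,i}=\E\big[A_j(\xi)\big],\qquad\text{where }\xi\sim\D^j_{N_j(n,i)} .
\]
For real numbers $x_1,\dots,x_{q-1}$, let $\mathrm{dig}(x_1,\dots,x_{q-1})$ be the largest $i\in\{0,\dots,q-1\}$ such that $x_1,\dots,x_i$ are all negative.

Suppose that the problems and predictors of the rounds before $j$ have been defined.

\begin{algorithm}[Calibration for round $j$]\label{alg:cal}
For each $j'<j$ and $1\le i<q$, estimate $\alpha_{j',i}$ by the average $\tilde\alpha_{j',i}$ of $4Jq/\eps^3$ pairwise independent runs of $A_{j'}$ on inputs from $\D^{j'}_{N_{j'}(n,i)}$. Output the digits
\[
\tilde\imath_{j'}=\mathrm{dig}(\tilde\alpha_{j',1},\dots,\tilde\alpha_{j',q-1}),\qquad j'=1,\dots,j-1 .
\]
\end{algorithm}

By Chebyshev's inequality and a union bound over fewer than $Jq$ estimates,
\begin{equation}\label{eq:estimates}
\Pr\big[\text{every estimate has error at most }\eps/2\big]\ge1-\eps .
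\end{equation}
Different estimates need not be independent for this. When $j=1$ there is nothing to compute.

An instance of length $N_j(n,i)$ is a pair $(\omega,\rho)$. Here $\omega$ is a random seed, and $\rho$ is an independent string that occupies the remaining bits. The string $\rho$ determines digits $\tilde\imath_1,\dots,\tilde\imath_{j-1}$ in one of two ways.
\begin{itemize}
\item \textbf{Under (S),} the sampler runs Algorithm~\ref{alg:cal} with independent runs. It writes the resulting digits at the beginning of $\rho$ and pads with zeros.

\item \textbf{Under (U),} the string $\rho$ is uniform, and the digits are obtained by running Algorithm~\ref{alg:cal} with $\rho$ as its only source of randomness. One run of an earlier predictor consumes at most $\ell=3\cdot10^{j-1}n^C$ random bits, counting both its input and its coins. Since $|\rho|\ge10^jn^C-W\ge2\ell$, we can read two elements $\rho_0,\rho_1\in\F_{2^\ell}$ from $\rho$. The runs use the strings $\rho_0+x\rho_1$ for distinct $x\in\F_{2^\ell}$. These strings are uniform and pairwise independent, as in~\cite{CG89}.
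\end{itemize}
In both cases we define
\[
L_j(\omega,\rho)=F_{\tau(\tilde\imath_1,\dots,\tilde\imath_{j-1},i)}(\omega).
\]

The digits can be computed from the instance in deterministic polynomial time, so $L_j\in\NP$. Under (S), the sampler for $\D^j$ makes polynomially many calls to earlier samplers and predictors. The depth of this recursion is constant, so $\D^j$ is samplable. Thus the hypothesis applies and provides $A_j$.

\subsection{The search algorithm}

Let $A_{j,i}$ be the following randomized procedure on seeds. Given $\omega$, it samples $\rho$ as in round $j$ at length $N_j(n,i)$, and returns $A_j(\omega,\rho)$. It runs in polynomial time, and $\E[A_{j,i}]=\alpha_{j,i}$ on a random seed.

\begin{algorithm}[Witness search]\label{alg:search}
The input is $x\in\bits^n$. For all $1\le j\le J$, $0\le i<q$ and $0\le a\le d$, let $\Phi=\Find_a^{A_{j,i}}$ and run $\Solve^\Phi_a(x)$, with $\Lambda$ as in Theorem~\ref{thm:find}. If any of these runs returns a witness, output it.
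\end{algorithm}

The algorithm runs in polynomial time and never outputs an invalid witness. It does not need to know which triple $(j,i,a)$ is useful.

\section{Proof of Correctness}\label{sec:correct}

\subsection{Some predictor has noticeable covariance}

\begin{lemma}\label{lem:informative}
Let $n$ be large, and suppose that some $x\in\bits^n$ has a witness. Then there are $j$, $i$ and a test $\tau$ with $\mu(\tau)\le2$ such that $\Cov(A_{j,i},F_\tau)\ge\eps$.
\end{lemma}

\begin{proof}
Assume that there are no such $j,i,\tau$. Let $i_j^*=\mathrm{dig}(\alpha_{j,1},\dots,\alpha_{j,q-1})$ be the digit given by the exact means. Call round $j$ \emph{stable} if all estimates of these means with error at most $\eps/2$ give the same digit $i^*_j$. For this it suffices that $|\alpha_{j,i}|\ge\eps$ whenever $1\le i\le\min\{i_j^*+1,q-1\}$.

\begin{claim}\label{claim:sign}
Suppose that all rounds before $j$ are stable, and that $\tau=\tau(i_1^*,\dots,i_{j-1}^*,i)$ has load $\mu\le2$. Then $|\alpha_{j,i}|\ge\eps$ and $|\mu-\ln2|\ge\eps/4$, and $\alpha_{j,i}$ has the same sign as $\mu-\ln2$.
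\end{claim}
\begin{proof}
By stability and \eqref{eq:estimates}, with probability at least $1-\eps$ the string $\rho$ determines the digits $i_1^*,\dots,i_{j-1}^*$. In that event $L_j(\omega,\rho)=F_\tau(\omega)$. So \eqref{eq:adv} gives $\E[A_{j,i}F_\tau]\ge4\eps-2\eps$. The covariance is less than $\eps$ by assumption, and hence
\[
\alpha_{j,i}\cdot\E[F_\tau]\ge\eps .
\]
Both factors lie in $[-1,1]$. They therefore have the same sign, and each has absolute value at least $\eps$.

By Lemma~\ref{lem:bias} we have $|\E[F_\tau]-\psi(\mu)|\le3\eta\le\eps/2$. Thus $\psi(\mu)$ has this sign too, and $|\psi(\mu)|\ge\eps/2$. The claim follows because $\psi$ is increasing and $2$-Lipschitz on $[0,\infty)$, and $\psi(\ln2)=0$.
\end{proof}

Write $\tau(i_1^*,\dots,i_j^*)=(a,u_j)$, where $a$ does not depend on $j$, and let $\nu=|Y|2^{-a-b}$. The load of $(a,u)$ is then $\nu u$. We show by induction on $j$ that round $j$ is stable and that
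\begin{equation}\label{eq:invariant}
\nu u_j<\ln2\le\nu\,(u_j+q^{J-j}).
\end{equation}

\paragraph{The first round.}
For $0\le i\le d$ the load of $\tau(i)$ is $|Y|2^{i-d-s-1}$. For $i=0$ this is at most $2^{-s-1}<\ln2$. For $i=d$ it is at least $2^{k-s-1}>\ln2$. Let $i<d$ be the last index whose load is less than $\ln2$.

The tests $\tau(1),\dots,\tau(i+1)$ have load less than $2\ln2<2$, so Claim~\ref{claim:sign} applies to them. It shows that $\alpha_{1,1},\dots,\alpha_{1,i}\le-\eps$ and $\alpha_{1,i+1}\ge\eps$. Hence $i_1^*=i$ and the round is stable. Since $u_1=2^s=q^{J-1}$, the two bounds in \eqref{eq:invariant} are the loads of $\tau(i)$ and $\tau(i+1)$, as required.

\paragraph{The later rounds.}
Let $j\ge2$. The test $\tau(i_1^*,\dots,i_{j-1}^*,i)$ has load $\nu(u_{j-1}+iq^{J-j})$. This is less than $\nu2^{s+1}=2\nu u_1<2$, so Claim~\ref{claim:sign} applies for every $0\le i<q$. Therefore the round is stable, and $i_j^*$ is the largest $i<q$ whose load is less than $\ln2$. Such an index exists by the lower bound in \eqref{eq:invariant} for $j-1$.

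This gives the lower bound in \eqref{eq:invariant} for $j$. If $i_j^*<q-1$, the upper bound follows from the maximality of $i_j^*$. If $i_j^*=q-1$, it is the upper bound for $j-1$.

\paragraph{The contradiction.}
For $j=J$, inequality \eqref{eq:invariant} gives
\[
0<\ln2-\nu u_J\le\nu<2^{-s}\le\eps^3 .
\]
On the other hand, Claim~\ref{claim:sign} with $j=J$ and $i=i_J^*$ gives $|\nu u_J-\ln2|\ge\eps/4$. These bounds are incompatible for large $n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $n$ be large. We claim that
\begin{equation}\label{eq:search}
\Pr_{x\in\bits^n,\ \mathrm{coins}}[x\text{ has a witness and Algorithm~\ref{alg:search} finds none}]\le\frac1n .
\end{equation}
This is trivial if no $x$ has a witness. Otherwise Lemma~\ref{lem:informative} provides $j$, $i$ and $\tau=(a,u)$. By Theorem~\ref{thm:find}, $\Find_a^{A_{j,i}}$ is an $(a,\Lambda)$-finder, and Theorem~\ref{thm:solve} then gives \eqref{eq:search}.

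Now let $L\in\NP$. Fix a standard pairing function $(n',t)\mapsto n$ with $\max\{n',t\}\le n\le\poly(n',t)$. Let $R$ be the relation that, on an input of length $n$, applies the witness relation of $L$ to the first $n'$ bits. Let $n_0$ be such that \eqref{eq:search} holds for this $R$ and all $n\ge n_0$.

Given $x'\in\bits^{n'}$ and an error parameter $\delta'$, take $t=\lceil4/\delta'\rceil+n_0$. Extend $x'$ by random bits to length $n$, run Algorithm~\ref{alg:search}, and accept if and only if it finds a witness. The running time is $\poly(n'/\delta')$, and the error probability averaged over a uniform $x'$ is at most $\delta'/4$. By Markov's inequality, the error probability is less than $1/4$ for all but a $\delta'$ fraction of the inputs $x'$. So $L$ is in $\HeurBPP$ under the uniform distribution. Theorem~\ref{thm:IL} completes the proof. \qed

\section{Predictors Yield Finders}\label{sec:find}

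This section proves the first decoding theorem.

\begin{restated}[Theorem~\ref{thm:find}, restated]
If $\tau=(a,u)$ has load at most $2$ and $\Cov(A,F_\tau)\ge\eps$, then $\Find_a^A$ is an $(a,\Lambda)$-finder, where $\Lambda\le\poly(n)$.
\end{restated}

For $\lambda=(\lambda_0,\dots,\lambda_d)\in\F_2^{d+1}$ and $g\in\mathcal G$, let $\lambda\otimes g=(\lambda_0g,\dots,\lambda_dg)\in\mathcal H$. Writing $\bar y=(1,y)\in\F_2^{d+1}$, we have
\begin{equation}\label{eq:shift}
(\lambda\otimes g)(y)=\ip{\lambda}{\bar y}\cdot g(y).
\end{equation}
So adding $\lambda\otimes g$ to $h$, for a random $g$, resamples $h$ where $\ip\lambda{\bar y}=1$ and leaves it unchanged elsewhere.

For fixed $(M,v)$, let $f(h)\in[-1,1]$ be the mean output of $A(M,v,h)$, and define
\[
\varphi(\lambda)=\E_{h\in\mathcal H,\ g\in\mathcal G}\big[f(h)\,f(h+\lambda\otimes g)\big].
\]
Two calls to $A$ with independent coins implement a sampling oracle for $\varphi$. Set
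\[
\kappa=10^{-8}\eps^22^{-s},\qquad\Lambda=\frac{64}{\eps\kappa^2}.
\]

\begin{algorithm}[$\Find_a^A$]
The input is $(M,v)$. Run the algorithm of Theorem~\ref{thm:GL} on $\varphi$ with threshold $\kappa$, and pick a random element of the resulting list. If it equals $\bar y$ for some $y\in\cell_a(M,v)$, output $y$. Otherwise, or if the list is empty, output $\bot$.
\end{algorithm}

\subsection{Fixing the cell}

Call $(M,v)$ \emph{good} if $\pi|P|\le3$ and $\Cov_h(f,F_\tau)\ge\eps/4$.

\begin{claim}\label{claim:good}
A random pair $(M,v)$ is good with probability at least $\eps/8$.
\end{claim}
\begin{proof}
We have
\[
\Cov(A,F_\tau)=\E_{M,v}\big[\Cov_h(f,F_\tau)\big]+\E_{M,v}\Big[\E_h[f]\cdot\big(\E_h[F_\tau]-\E[F_\tau]\big)\Big].
\]
By the third item of Lemma~\ref{lem:bias}, the last term is at most $6\eta\le\eps/2$ in absolute value. So $\Cov_h(f,F_\tau)$ has mean at least $\eps/2$. It never exceeds $1$, and hence it is at least $\eps/4$ with probability at least $\eps/4$. By the first item of Lemma~\ref{lem:bias}, the requirement $\pi|P|\le3$ costs at most $2\eta^2\le\eps/8$.
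\end{proof}

\subsection{From covariance to heavy coefficients}

Fix a good pair $(M,v)$, and expand $f=\sum_\chi\widehat f(\chi)\chi$ in the characters of the $\F_2$-vector space $\mathcal H$. In this subsection $T$ ranges over the subsets of $P$ with $1\le|T|<n$. A \emph{character of type $T$} is a function
\[
\chi(h)=(-1)^{\sum_{y\in T}\ip{\theta_y}{h(y)}},\qquad\text{where }\theta_y\in\F_2^b\setminus\{0\}\text{ for all }y\in T .
\]
By $2n$-wise independence these characters are nontrivial, and different choices of $T$ and $(\theta_y)$ give different characters. Let $\wt(T)$ be the sum of $\widehat f(\chi)^2$ over the characters of type $T$.

\begin{claim}\label{claim:weight}
$\sum_T2^{-|T|}\wt(T)\ge e^{-12}\eps^2/100$.
\end{claim}
\begin{proof}
Since $F_\tau=1-2G$, we have $|\Cov(f,G)|\ge\eps/8$. The second item of Lemma~\ref{lem:bias} then gives $|\Cov(f,G')|\ge\eps/8-2^{1-n}\ge\eps/10$.

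Put $X_T=\prod_{y\in T}(I_y-\pi)$. Substituting $I_y=\pi+(I_y-\pi)$ in $G'$ yields $G'=\mathrm{const}+\sum_Tc_TX_T$, where
\[
c_T=(-1)^{|T|}\sum_{0\le i<n-|T|}\binom{|P|-|T|}{i}(-\pi)^i,\qquad\text{so}\quad|c_T|\le e^{\pi|P|}\le e^3 .
\]
Each $I_y-\pi$ is a mean zero function of $h(y)$. Therefore $X_T$ is a linear combination of characters of type $T$, and in particular it has mean zero. Moreover $\E[X_T^2]=(\pi(1-\pi))^{|T|}\le\pi^{|T|}$. It follows that $|\E[fX_T]|\le(\pi^{|T|}\wt(T))^{1/2}$. By the Cauchy--Schwarz inequality,
\[
\frac{\eps^2}{100}\le e^6\Big(\sum_T(\pi^{|T|}\wt(T))^{1/2}\Big)^2
\le e^6\Big(\sum_T(2\pi)^{|T|}\Big)\Big(\sum_T2^{-|T|}\wt(T)\Big).
\]
Finally, $\sum_T(2\pi)^{|T|}\le(1+2\pi)^{|P|}\le e^6$.
\end{proof}

\begin{claim}\label{claim:heavy}
$\sum_{y\in P}\widehat\varphi(\bar y)\ge\sum_T2^{-|T|}\wt(T)$.
\end{claim}
\begin{proof}
For an arbitrary character $\chi$ of $\mathcal H$, let
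\[
V_\chi=\{\lambda\in\F_2^{d+1}:\ \chi(\lambda\otimes g)=1\text{ for all }g\in\mathcal G\}.
\]
The map $(\lambda,g)\mapsto\lambda\otimes g$ is bilinear. So $V_\chi$ is a subspace, and $\E_g[\chi(\lambda\otimes g)]$ equals $1$ for $\lambda\in V_\chi$ and $0$ otherwise. Hence
\[
\varphi(\lambda)=\sum_\chi\widehat f(\chi)^2\,\mathbf 1[\lambda\in V_\chi],
\qquad
\widehat\varphi(\zeta)=\sum_\chi\widehat f(\chi)^2\,\frac{\mathbf 1[\zeta\in V_\chi^\perp]}{|V_\chi^\perp|}.
\]
All terms are nonnegative, so for a lower bound we may keep only the characters that have a type.

Let $\chi$ have type $T$. By \eqref{eq:shift},
\[
\chi(\lambda\otimes g)=(-1)^{\sum_{y\in T}\ip\lambda{\bar y}\ip{\theta_y}{g(y)}}.
\]
The values $g(y)$ for $y\in T$ are independent and uniform, and each $\theta_y$ is nonzero. So $\lambda\in V_\chi$ if and only if $\ip\lambda{\bar y}=0$ for all $y\in T$. Thus $V_\chi^\perp$ is the span of $\{\bar y:y\in T\}$, which has at most $2^{|T|}$ elements. Consequently $\chi$ contributes at least $2^{-|T|}\widehat f(\chi)^2$ to $\widehat\varphi(\bar y)$ for each $y\in T$.
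\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:find}]
For a good pair we have $|P|\le3/\pi\le6\cdot2^s$. By Claims~\ref{claim:weight} and~\ref{claim:heavy}, some $y\in P$ satisfies
\[
\widehat\varphi(\bar y)\ge\frac{e^{-12}\eps^2}{600\cdot2^s}\ge\kappa .
\]
By Theorem~\ref{thm:GL}, the algorithm outputs this $y$ with probability at least $\frac12\cdot\frac{\kappa^2}4$. With Claim~\ref{claim:good}, it outputs an element of $Y$ with probability at least $\eps\kappa^2/64=1/\Lambda$. Also $|Y|2^{-a}=\mu(\tau)/\pi\le2^{s+2}\le\Lambda$. Both $\Lambda$ and the running time are polynomial by \eqref{eq:params}.
\end{proof}

\section{Finders Yield Witnesses}\label{sec:solve}

It remains to prove the second decoding theorem.

\begin{restated}[Theorem~\ref{thm:solve}, restated]
If $\Phi$ is an $(a,\Lambda)$-finder with $\Lambda\le\poly(n)$, then the probability that a uniform $x\in\bits^n$ has a witness and $\Solve_a^\Phi(x)$ finds none is at most $1/n$.
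\end{restated}

We use the finder in two ways: to sample tuples, and to test a given tuple by planting it in a cell. For $y\in\F_2^d$ define
\[
\mathrm{out}(y)=\Pr[\Phi(M,v)=y],\qquad B(y)=\Pr\big[\Phi(M,v)=y\ \big|\ y\in\cell_a(M,v)\big].
\]
We have a sampling oracle for $B$. It chooses $(M,v)$ at random, overwrites the first $a$ coordinates of $v$ with those of $My$, and checks whether $\Phi$ returns $y$.

\begin{claim}\label{claim:B}
The function $B$ satisfies
\[
\textup{(i)}\ \ \E_{y\in Y}[B(y)]\ge\frac1{\Lambda^2},\qquad
\textup{(ii)}\ \ \sum_{y\in\F_2^d}B(y)\le\Lambda|Y|,\qquad
\textup{(iii)}\ \ \mathrm{out}(y)\ge\frac{B(y)}{\Lambda|Y|}.
\]
\end{claim}
\begin{proof}
Let $K=|Y|2^{-a}\le\Lambda$. This is the expected number of elements of $Y$ in the cell. The cell contains such an element with probability at least $1/\Lambda$, so $K\ge1/\Lambda$. The finder only outputs elements of the cell, and therefore $\mathrm{out}(y)=2^{-a}B(y)=KB(y)/|Y|$. Now (i) follows from $\sum_{y\in Y}\mathrm{out}(y)\ge1/\Lambda$ and $K\le\Lambda$. Items (ii) and (iii) follow from $\sum_y\mathrm{out}(y)\le1$ and $K\ge1/\Lambda$.
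\end{proof}

For a $k$-tuple $y$ of queries, let $y_{-i}$ be the tuple with its $i$th entry removed. When the position $i$ is understood, $(y';z)$ denotes the result of inserting the query $z$ at position $i$ of the $(k-1)$-tuple $y'$. Set
\[
\gamma=\frac1{2k\Lambda^2},\qquad\gamma_0=\frac{\gamma^3}{16k\Lambda}.
\]

\begin{algorithm}[$\Solve_a^\Phi$]
A \emph{trial} on a puzzle $p$ with first component $x$ has three steps.
\begin{enumerate}
\item Run $\Phi$ on a random $(M,v)$ to get a tuple $y$, and stop if it returns $\bot$. Pick a random $i\in\{1,\dots,k\}$ and let $y'=y_{-i}$.
\item Run the algorithm of Theorem~\ref{thm:GL}, with threshold $\gamma/2$, on the function
\[
\varphi_{y',p}(r)=B\big(y';(p,r,0)\big)-B\big(y';(p,r,1)\big).
\]
\item If the list contains a string $w$ with $R(x,w)$, the trial succeeds and returns $w$.
\end{enumerate}
On input $x$, perform $\lceil16(m+1)n/\gamma_0\rceil$ independent trials, each on a random puzzle with first component $x$. Output any witness that is found.
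\end{algorithm}

\begin{lemma}\label{lem:bad}
Let $\Bad$ be the set of isolating puzzles on which a trial succeeds with probability less than $\gamma_0$. Then $\Bad$ contains less than a $\delta$ fraction of all puzzles.
\end{lemma}

\begin{proof}
Suppose that it contains at least a $\delta$ fraction. Let $Q_0$ be the uniform distribution on $Z$. Let $Q_1$ be the following distribution: draw $(p,r,\sigma)$ from $Q_0$ and, if $p\in\Bad$, replace $\sigma$ by a fresh random bit.

An isolating puzzle has exactly one positive query for each $r$. This has two consequences. First, $Q_1$ gives every query mass at most $1/|Z|$, and it gives mass $1/(2|Z|)$ to every query whose puzzle is in $\Bad$. Second, under both $Q_0$ and $Q_1$ the puzzle lies in $\Bad$ with probability
\[
\beta=\frac{2^m|\Bad|}{|Z|}\ge\frac\delta2,
\]
where we used that each puzzle has $2^{m+1}$ queries in all.

\paragraph{The test separates $Q_0^k$ from $Q_1^k$.}
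A tuple drawn from $Q_1^k$ has on average $\beta k\ge n/2$ entries whose puzzle is in $\Bad$. By the Chernoff bound, it has fewer than $n/4$ such entries with probability at most $e^{-n/16}$. A tuple with at least $n/4$ such entries has mass at most $2^{-n/4}/|Y|$. So by Claim~\ref{claim:B}(ii),
\[
\E_{y\sim Q_1^k}[B(y)]\le e^{-n/16}+\Lambda2^{-n/4}\le\frac1{2\Lambda^2}.
\]
On the other hand, $\E_{y\sim Q_0^k}[B(y)]\ge\Lambda^{-2}$ by Claim~\ref{claim:B}(i).

By a hybrid argument there is a position $i$ with the following property. Let $\Pi=Q_1^{i-1}\times Q_0^{k-i}$ be the distribution of the other entries, and let
\[
\Delta(y')=\E_{z\sim Q_0}[B(y';z)]-\E_{z\sim Q_1}[B(y';z)].
\]
Then $\E_{y'\sim\Pi}[\Delta(y')]\ge\gamma$. Put $\Gamma=\{y':\Delta(y')\ge\gamma/2\}$. Since $\Delta\le1$, we have $\Pi(\Gamma)\ge\gamma/2$.

\paragraph{The finder hits $\Gamma$.}
For $y'\in\Gamma$ we have $\sum_{z\in Z}B(y';z)\ge|Z|\Delta(y')\ge\gamma|Z|/2$. Also $\Pi(y')\le|Z|^{-(k-1)}$. By Claim~\ref{claim:B}(iii), the finder outputs a tuple $y$ with $y_{-i}=y'$ with probability at least
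\[
\frac{\gamma|Z|}{2\Lambda|Y|}\ge\frac\gamma{2\Lambda}\,\Pi(y').
\]
Summing over $\Gamma$, the first step of a trial picks this position $i$ and some $y'\in\Gamma$ with probability at least $\gamma^2/(4k\Lambda)$. This step does not depend on the puzzle.

\paragraph{Tuples in $\Gamma$ reveal solutions.}
For $p\in\Bad$,
\[
\widehat\varphi_{y',p}(w_p)=\E_r\Big[B\big(y';(p,r,\ip r{w_p})\big)-B\big(y';(p,r,\ip r{w_p}+1)\big)\Big].
\]
The distributions $Q_0$ and $Q_1$ differ only on puzzles in $\Bad$. All of these puzzles are equally likely, and on them $Q_1$ flips $\sigma$ with probability $1/2$. Therefore
\[
\Delta(y')=\frac\beta2\,\E_{p\in\Bad}\big[\widehat\varphi_{y',p}(w_p)\big].
\]
For $y'\in\Gamma$ the expectation on the right is thus at least $\gamma$. Each term is at most $1$, so $\widehat\varphi_{y',p}(w_p)\ge\gamma/2$ for at least a $\gamma/2$ fraction of $p\in\Bad$. For such $p$, the second step lists $w_p$ with probability at least $1/2$.

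Altogether, a trial on a random $p\in\Bad$ succeeds with probability at least
\[
\frac{\gamma^2}{4k\Lambda}\cdot\frac\gamma2\cdot\frac12=\gamma_0 .
\]
This contradicts the definition of $\Bad$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solve}]
Call $x$ \emph{exceptional} if at least a $\frac1{16(m+1)}$ fraction of its puzzles lie in $\Bad$. By Lemma~\ref{lem:bad} and Markov's inequality, the fraction of exceptional inputs is at most $16(m+1)\delta=\frac1{2n}$.

Suppose that $x$ has a witness and is not exceptional. By Claim~\ref{claim:VV}, at least a $\frac1{16(m+1)}$ fraction of its puzzles are isolating and outside $\Bad$. So each trial succeeds with probability at least $\frac{\gamma_0}{16(m+1)}$, and all trials fail with probability at most $e^{-n}\le\frac1{2n}$. The running time is polynomial because $k$ and $\Lambda$ are.
\end{proof}

\end{document}
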